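# Hölder regularity for first-order mean field games with vacuum in every dimension

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the density of a first-order mean field game with power-like coupling and uniformly convex Hamiltonian is locally Hölder continuous. This holds in every dimension, for every power, and with no lower bound on the density. In the time-dependent problem, the gradient of the value function is bounded and Hölder continuous on the occupied set, up to the free boundary. In the stationary problem we allow sources and an obstacle. As a further consequence, the optimal flow in the widely degenerate equation of congested traffic is Hölder continuous, which answers an open question.

## 1. Introduction

We study the system
$$-u_t+H(Du)=g(m)+V(t,x),\qquad m_t-\operatorname{div}(m\,DH(Du))=0, \tag{1}$$
and its stationary and obstacle versions. The model coupling is $g(m)=m^\alpha$. In the vacuum $\{m=0\}$, the first equation is relaxed to the inequality $\le$ and all ellipticity is lost.

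### Previous results

Gomes and Patrizi [GP] introduced the stationary obstacle problem. They obtained $u\in W^{1,\infty}\cap W^{2,2}$ and $m\in L^\infty\cap W^{1,2}$. Their hypotheses exclude vacuum and, in dimension $n>2$, bound $\alpha$ from above.

Weak solutions of (1) were constructed in [CG, CGPT, GMST]. In general dimension, the known estimates for the density are Sobolev bounds [PS, GM] and $L^\infty$ bounds [LS]. For Hölder continuity of $u$ in stationary problems, see [AGDU]. Lions's elliptic reformulation gives classical solutions when the coupling prevents vacuum [M1, P].

With vacuum and $n=1$, Cardaliaguet, Munoz and Porretta [CMP] proved Hölder continuity of $m$ and $Du$ under assumptions on the initial density. Munoz [M3] then obtained the optimal regularity. For $n>1$, Munoz [M2] identifies two major obstacles: there is no continuity result for $m$, and no gradient estimate without positivity of the initial density.

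A closely related equation comes from congested traffic [BCS]:
$$-\operatorname{div}\Big((|Du|-1)_+^{\theta}\frac{Du}{|Du|}\Big)=f,\qquad \theta>0. \tag{2}$$
Continuity of its flux was proved by Santambrogio and Vespri [SV] in the plane and by Colombo and Figalli [CF] in all dimensions. See [BDGP, S] for extensions. Hölder continuity is stated as open, even for the model equation, in [S, Remark 3.8].

### New results

Fix $\alpha>0$ and $\Lambda\ge1$. Throughout, $g\in C[0,\infty)\cap C^\infty(0,\infty)$ satisfies
$$g(0)=0,\qquad \Lambda^{-1}m^{\alpha-1}\le g'(m)\le\Lambda m^{\alpha-1},\qquad |g''(m)|\le\Lambda m^{\alpha-2}. \tag{G}$$
Put $\phi(s)=g^{-1}(s_+)$ and $\Phi(s)=\int_0^s\phi$. We write $w=g(m)$, $X=(t,x)$ and $\nabla=(\partial_t,D)$.

Let $U\subset\mathbb R^{1+n}$ be open. A pair $(v,\omega)$ is *admissible* if $v\in L^1_{\rm loc}$, $Dv\in L^2_{\rm loc}$, $0\le\omega\in L_{\rm loc}^{1+1/\alpha}$, and
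$$-v_t+H(Dv)\le\omega+V\quad\text{in }\mathcal D'(U).$$
We call $(u,m)$ a *variational solution* of (1) if $(u,w)$ is admissible and
$$\int\big(\Phi(\omega)-\Phi(w)\big)\ge0 \tag{3}$$
for every admissible $(v,\omega)$ that equals $(u,w)$ outside a compact set and has $v-u$ bounded.

The usual weak solutions of the initial–terminal and planning problems minimize $\int\Phi(\omega)$ plus boundary terms; see [CG], [GM, §2] and [GMST]. They are therefore variational solutions.

**Theorem 1.** *Let $n\ge1$, and let $V$ and $H$ be smooth, with*
$$\Lambda^{-1}I\le D^2H\le\Lambda I,\qquad |D^3H(p)|\le\Lambda(1+|p|)^{-1}. \tag{4}$$
*There is $\beta=\beta(n,\alpha,\Lambda)>0$ such that every variational solution of (1) has the following properties.*

1. *$g(m)\in C^{0,\beta}_{\rm loc}(U)$. In particular, $m$ is locally Hölder continuous.*
2. *In the open set $\{m>0\}$, the pair $(u,m)$ is a smooth solution of (1).*
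3. *For every compact $\mathcal K\subset U$, the gradient $\nabla u$ is bounded and uniformly $\beta$-Hölder continuous on $\mathcal K\cap\{m>0\}$.*

Nothing is assumed about initial or terminal data.

For the stationary problem, let $\Omega\subset\mathbb R^n$ be open and let $2\le n<q<\infty$. Let $H(x,p)$ be smooth, with
$$\Lambda^{-1}I\le D^2_{pp}H\le\Lambda I,\qquad |D^2_{xp}H|\le C(1+|p|)\ \text{ locally uniformly in }x. \tag{5}$$

**Theorem 2.** *Let $f\in L^q_{\rm loc}(\Omega)$, and let $\psi$ be smooth or identically $+\infty$. Suppose $u\in W_{\rm loc}^{1,2+2/\alpha}$ is a local minimizer of*
$$\int \Phi(H(x,Du))-fu\qquad\text{subject to }u\le\psi. \tag{6}$$
*Then $u$ is locally Lipschitz. The density $m=\phi(H(x,Du))$ and the flux $J=mD_pH(x,Du)$ are Hölder continuous on each compact subset of $\Omega$. If $|D_p^3H|\le\Lambda$, the exponent depends only on $n,\alpha,\Lambda,q$.*

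The case $f=0$, $\psi=+\infty$ covers ergodic games. For the problem of [GP] we obtain the following, with no positivity assumption on $H$ and no restriction on $\alpha>0$.

**Corollary 3.** *On $\mathbb T^n$, assume (G) and (5). Let $\psi$ be smooth, and let $0\le f\in L^q$ with $f\not\equiv0$. The system*
$$u\le\psi,\qquad H(x,Du)_+=g(m),\qquad -\operatorname{div}(mD_pH(x,Du))\le f\ \text{ with equality in }\{u<\psi\}$$
*has a solution with $u$ Lipschitz. The density and flux of such a solution are unique and Hölder continuous. If $f>0$ a.e., then $u$ is unique too.*

**Corollary 4.** *If $u\in W^{1,1+\theta}_{\rm loc}$ solves (2) with $f\in L^q_{\rm loc}$, then $(|Du|-1)_+Du/|Du|\in C^{0,\beta}_{\rm loc}$ for some $\beta=\beta(n,\theta,q)>0$.*

The example $H=|p|^2/2$, $V=-x_1$, $u=0$, $g(m)=(x_1)_+$ shows that $m$ need not be Lipschitz when $\alpha>1$. We do not determine the optimal exponent or the regularity of the free boundary.

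### Method

Where $w\approx\mu$, the system is uniformly elliptic in tubes of duration $r$ and width $r\sqrt\mu$ that follow the agents. This intrinsic scaling was used for $n=1$ in [CMP]. The difficulty is to control the rescaled value function as $\mu\to0$.

Our main observation, Lemma 7, is that this control renews itself. At an occupied point, comparison forward and backward in time traps $u$ near an affine function, with a constant that does not depend on the previous bound. This is an approximate form of the mechanism behind Mather's graph theorem [Ma].

A Bernstein estimate, in the spirit of Lions's reformulation, then bounds the flux. An alternative of the kind used in [D, CF] either lowers $\sup w$ by a fixed factor or gives uniform ellipticity. The constants are the same at every scale, and this yields a Hölder modulus.

Besides standard elliptic theory [GT, LU], we use two qualitative results.

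**(A)** ([CF]; see also [S, Theorem 1.3].) Let $E$ be compact and strictly convex with nonempty interior. Let $F\ge0$ be convex and $C^1$, zero on $E$, and $C^2$ with positive definite Hessian outside $E$. If $v$ is locally Lipschitz and $\operatorname{div}DF(Dv)\in L^q$ with $q>n$, then $\Psi(Dv)$ is continuous for every continuous $\Psi$ vanishing on $E$.

**(B)** ([T].) Let $F\in C^1(\mathbb R^n)\cap C^2(\mathbb R^n\setminus\{0\})$ have Hessian comparable to $(\kappa+|p|)^{P-2}I$, where $P>1$ and $\kappa\in\{0,1\}$. Then bounded $W^{1,P}$ solutions of $\operatorname{div}DF(Dv)=0$ are $C^1$.

## 2. Regular solutions and scaling

In §§2–4, $B_r$ is a ball in $\mathbb R^{1+n}$ and $B'_r$ is a ball in $\mathbb R^n$. The functions $V$ and $H$ are smooth, and
$$\Lambda^{-1}I\le D^2H\le\Lambda I,\qquad |D^3H|\le\Lambda. \tag{H}$$
A constant is *universal* if it depends only on $n,\alpha,\Lambda$. Further dependence is displayed.

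A locally Lipschitz function $u$ is a *regular solution* if:

- $w=(-u_t+H(Du)-V)_+$ has a continuous representative;
- $u$ is smooth in $\{w>0\}$;
- $\nabla\cdot(m\mathbf b)=0$ in distributions, where $m=\phi(w)$, $b=DH(Du)$ and $\mathbf b=(-1,b)$.

No estimate below depends on the Lipschitz constant of $u$ or on the modulus of continuity of $w$.

Adding a constant to $u$ preserves regular solutions. So does replacing $(u,V)$ by $(u+ct,V-c)$, or by $(-u(-X),V(-X))$.

For $r,\mu>0$ and $\xi\in\mathbb R^n$, put
$$\pi_\xi(t,x)=\xi\cdot x+tH(\xi),\qquad T(t,x)=\big(rt,\ r\sqrt\mu\,x-rt\,DH(\xi)\big).$$
The *$(r,\mu,\xi)$-rescaling* is
$$\hat u=\frac{(u-\pi_\xi)\circ T}{r\mu},\qquad \hat V=\frac{V\circ T}{\mu},\qquad \hat g(s)=\frac{g(\mu^{1/\alpha}s)}{\mu},$$
$$\hat H(p)=\frac{H(\xi+\sqrt\mu\,p)-H(\xi)-\sqrt\mu\,DH(\xi)\cdot p}{\mu}.$$
By direct substitution, $\hat u$ is a regular solution for these data, and
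$$w\circ T=\mu\hat w,\qquad Du\circ T=\xi+\sqrt\mu\,D\hat u. \tag{7}$$
Condition (G) and the Hessian bounds are preserved. The third derivative bound is preserved if $\mu\le1$. Also $\hat H(0)=0$ and $D\hat H(0)=0$.

For $K\ge1$ and $\varepsilon\le1$, a regular solution in $B_1$ is *$(K,\varepsilon)$-normalized* if $H(0)=V(0)=0$, $DH(0)=0$, and
$$w\le1,\qquad |u|\le K,\qquad |\nabla V|+|\nabla^2V|\le\varepsilon.$$

Let $L(v)=\sup_p(-p\cdot v-H(p))$. If $u$ is locally Lipschitz and $-u_t+H(Du)\le A$ a.e. in a convex set, then mollifying and integrating along segments gives
$$u(t,x)\le u(s,y)+(s-t)\Big[L\Big(\frac{y-x}{s-t}\Big)+A\Big]\qquad(t<s). \tag{8}$$

## 3. Three lemmas

**Lemma 5 (flux bound).** *A $(K,1)$-normalized solution satisfies $m|Du|\le C(K)$ in $B_{1/2}$.*

*Proof.* In $\{w>0\}$, set
$$p=Du,\quad R=|p|,\quad S=D^2u,\quad G=D^2H(p),\quad \ell=\log m,\quad \tau=\phi(w)/\phi'(w).$$
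By (G), $0<\tau\le C$ and $|\tau'|\le C$, where $\tau'=d\tau/dw$. Also $\nabla w=\tau\nabla\ell$ and $|\operatorname{div}G|\le C|S|$. Define
$$\mathsf D=-\partial_t+b\cdot D,\qquad \mathcal M\varphi=\mathsf D(\mathsf D\varphi)+\tau\operatorname{div}(GD\varphi).$$
The operator $\mathcal M$ has a nonnegative principal part and no zeroth-order term. The equations give
$$\mathsf D\ell=-\operatorname{div}b,\qquad \mathsf Dp=Dw+DV,\qquad \mathsf Du=w+V+b\cdot p-H(p).$$
Apply $\mathsf D$ to these identities, using $\partial_k\mathsf D=\mathsf D\partial_k+\partial_kb\cdot D$ and $Db=GS$. This yields
$$\begin{aligned}
\mathcal M\ell&=\operatorname{tr}(GSGS)-\tau\tau'\,GD\ell\cdot D\ell-\operatorname{div}(G\,DV),\\
\mathcal Mp_k&=-\tau'\,\partial_kw\,\operatorname{div}b-\partial_kb\cdot Dw+\mathsf D\partial_kV,\\
\mathcal Mu&=\mathsf DV+Gp\cdot(Dw+DV)+\tau\,p\cdot\operatorname{div}G.
\end{aligned}$$

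Let $\zeta=9/16-|X|^2$. The function $m|Du|e^{u^2/2}\zeta$, taken to be zero in the vacuum, is continuous on $\overline B_{3/4}$. Suppose its maximum is positive. At a maximum point,
$$Z=\ell+\log R+u^2/2+\log\zeta$$
satisfies $\nabla Z=0$ and $\mathcal MZ\le0$. Since $m\le C$, it suffices to bound $R\zeta$ at that point. We may therefore assume $R\ge R_0$, a large universal constant.

Put $\Xi=K+1/\zeta$. From $DZ=0$,
$$|D\ell|\le |S|/R+2\Xi R. \tag{9}$$
Moreover $\mathsf Du\ge R^2/(2\Lambda)-1\ge cR^2$. The three identities and the chain rule give
$$\begin{aligned}
\mathcal M\ell&\ge\Lambda^{-2}|S|^2-C|D\ell|^2-C(1+|S|),\\
\mathcal M\log R&\ge-C\big(1+|D\ell|^2+|S|^2/R^2\big),\\
\mathcal M(u^2/2)&\ge cR^4-CKR(1+|D\ell|+|S|),\\
\mathcal M\log\zeta&\ge-CR^2/\zeta^2-C(1+|D\ell|+|S|)/\zeta.
\end{aligned}$$
Add these inequalities, and use Young's inequality and (9):
$$0\ge\Big(\frac1{2\Lambda^2}-\frac C{R^2}\Big)|S|^2+cR^4-C\Xi^2R^2.$$
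For $R_0$ large this gives $R\le C\Xi$. Hence $R\zeta\le CK$. ∎

**Lemma 6 (alternative).** *For each $K$ there are $\varepsilon(K)>0$ and $\lambda(K)\in(3/4,1)$ such that every $(K,\varepsilon(K))$-normalized solution satisfies one of the following in $B_{1/8}$:*

*(a) $w\le\lambda(K)$;*

*(b) $w\ge1/2$, and $\partial_Eu\ge1/4$ for some constant vector $E$ with $|E|\le C(K)$.*

*Proof.* Constants here may depend on $K$. By Lemma 5, the field $\mathbf J=m\mathbf b$ is bounded in $B_{1/2}$, and $|Du|\le R_1(K)$ in $O=\{w>1/4\}\cap B_{1/2}$. Thus
$$a=\phi'(w)\,\mathbf b\otimes\mathbf b+m\operatorname{diag}(0,D^2H(Du))$$
is bounded and uniformly elliptic in $O$. For a constant vector $E$,
$$\partial_E\mathbf J=a\nabla\partial_Eu-\phi'(w)(\partial_EV)\mathbf b,\qquad \nabla\cdot\partial_E\mathbf J=0\quad\text{in }O. \tag{10}$$

For $|\xi|\le R_1$, let $E=(-1,DH(\xi))$ and
$$z=z_\xi=-u_t+H(\xi)+DH(\xi)\cdot(Du-\xi)-V\quad\text{in }\{w>0\}.$$
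Put $z=0$ in $\{w=0\}$. By convexity, $z\le w$, with equality where $Du=\xi$. In $O$ we have $\partial_E\mathbf J=a\nabla z+\mathbf h$, with $|\mathbf h|\le C\varepsilon$.

If $\gamma$ is smooth and constant on $(-\infty,1/2]$, then $\gamma(z)$ is smooth in all of $B_{1/2}$. Indeed, it is smooth in $\{w>0\}$ and constant in $\{w<1/2\}$.

We distinguish two cases, using a small constant $\nu>0$ fixed in the first.

*Case 1: $|\{z_\xi<3/4\}\cap B_{1/4}|\le\nu$ for some $|\xi|\le R_1$.* Let
$$k_j=\tfrac12+2^{-j-2},\qquad r_j=\tfrac18+2^{-j-3},\qquad A_j=\{z<k_j\}\cap B_{r_j}.$$
Take $\gamma$ smooth and nonincreasing, equal to $1$ below $k_{j+1}$ and to $0$ above $k_j$, with $|\gamma'|\le C2^j$. Let $\zeta$ be a standard cutoff between $B_{r_{j+1}}$ and $B_{r_j}$.

Test $\nabla\cdot\mathbf J=0$ with $\partial_E(\gamma(z)\zeta^2)$. The field $\zeta^2\nabla\gamma(z)$ has compact support in $O$, so we may integrate that term by parts. We get
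$$\int|\gamma'(z)|\,\zeta^2(a\nabla z+\mathbf h)\cdot\nabla z=-\int\mathbf J\cdot\partial_E\big(\gamma(z)\nabla\zeta^2\big).$$
Since $\mathbf J$ is bounded, Young's inequality gives $\int|\gamma'(z)|\,|\nabla z|^2\zeta^2\le C8^j|A_j|$. By the Sobolev inequality,
$$|A_{j+1}|\le\int(\gamma(z)\zeta)^2\le C|A_j|^{\frac2{n+1}}\int|\nabla(\gamma(z)\zeta)|^2\le C16^j|A_j|^{1+\frac2{n+1}}.$$
For $\nu$ small, independently of $\varepsilon\le1$, this forces $|A_j|\to0$. Hence $w\ge z\ge1/2$ in $B_{1/8}$. If $\varepsilon\le1/4$, we also have there
$$\partial_Eu=z+V+DH(\xi)\cdot\xi-H(\xi)\ge1/4.$$
This is (b).

*Case 2: $|\{z_\xi<3/4\}\cap B_{1/4}|>\nu$ for all $|\xi|\le R_1$.* Let $\Gamma(s)=(4s-3)_+^3$ and $y=\Gamma(z)\in[0,1]$. Extend $a$ by the identity and $\mathbf h$ by zero outside $O$. In $B_{1/2}$,
$$\nabla\cdot\big(a\nabla y+\Gamma'(z)\mathbf h\big)=\Gamma''(z)(a\nabla z+\mathbf h)\cdot\nabla z\ge-C\varepsilon^2.$$
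The weak Harnack inequality [GT, Theorem 8.18] gives $\inf_{B_{1/8}}(1-y)\ge c\nu-C\varepsilon$. For small $\varepsilon$, it follows that $z_\xi\le\lambda$ in $B_{1/8}$, with $\lambda\in(3/4,1)$ independent of $\xi$.

At each $X\in O\cap B_{1/8}$, choose $\xi=Du(X)$. This gives (a). ∎

**Remark.** Lemmas 5 and 6 use the bound on $D^3H(p)$ only for $|p|\ge1$.

**Lemma 7 (renewal).** *There is a universal $K_0$ with the following property. For every $K$ there is $r=r(K)>0$ such that, if $u$ is $(K,\varepsilon)$-normalized and $w(0)>0$, then for some $|\xi|\le C(K)$ and all $\mu\in[1/2,1]$, the $(r,\mu,\xi)$-rescaling of $u-u(0)$ is $(K_0,\varepsilon)$-normalized. Moreover, $\|T\|\le1/8$ and $\|T^{-1}\|\le C(K)$.*

*Proof.* Subtract $u(0)$, so that $u(0)=0$ and $|u|\le2K$. Let
$$A=4K+6,\qquad A'=1+\Lambda A^2/2,\qquad 0<h\le1/A'.$$

*Step 1: an almost optimal segment leaves the origin.* On $[0,h)\times\overline{B'}_{1/2}$ define
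$$\varphi_1=\min_{|y|\le1/2}\Big\{u(h,y)+(h-t)L\Big(\frac{y-x}{h-t}\Big)\Big\}-(h-t),\qquad \varphi_2=1-A|x|+A't.$$
Both are locally Lipschitz and satisfy $-\varphi_t+H(D\varphi)\le-1$ a.e. So does $\varphi=\min(\varphi_1,\varphi_2)$.

Set $\chi=(\varphi-u)_+$. It vanishes near $|x|=1/2$, because $\varphi_2\le-2K-1$ on that boundary. Taking $y=x$ in $\varphi_1$ shows that $\chi\to0$ uniformly as $t\uparrow h$. By convexity, a.e. in $\{m>0,\ \chi>0\}$,
$$\mathbf b\cdot\nabla\chi\le[-\varphi_t+H(D\varphi)]-[-u_t+H(Du)]\le-1-w-V\le0.$$
Test the continuity equation with $\chi$ times a nonnegative cutoff in time. It follows that $\int m\chi\,dx$ is nondecreasing in $t$. This quantity is nonnegative and tends to zero as $t\uparrow h$, so $m\chi\equiv0$.

Since $m(0)>0$ and $\varphi_2(0)=1$, we conclude that $\varphi_1(0)\le0$. Thus there is $v$ with $|hv|\le1/2$ and
$$u(h,hv)+hL(v)\le h. \tag{11}$$
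In particular, $h|v|^2\le2\Lambda(2K+1)$.

*Step 2: two-sided bounds.* Put $\xi=-DL(v)$. Then $v=-DH(\xi)$ and $L(v)+\xi\cdot v=-H(\xi)$. Since $w+V\le2$, we can apply (8) with endpoint $(h,hv)$. Combining it with (11) and $D^2L\le\Lambda I$ gives
$$u(t,x)\le\pi_\xi(t,x)+\frac\Lambda h|x-tv|^2+4h\qquad\text{for }(t,x)\in B_1,\ |t|\le h/2.$$
The same argument for $-u(-X)$ gives $\xi'$ and $v'=-DH(\xi')$ such that, in the same set,
$$u(t,x)\ge\pi_{\xi'}(t,x)-\frac\Lambda h|x-tv'|^2-4h.$$
Comparing these bounds at $t=0$, $|x|=h$ yields $|\xi-\xi'|\le2\Lambda+8$. Hence $|v-v'|\le C$. Furthermore,
$$(\pi_{\xi'}-\pi_\xi)(t,tv+y)=(\xi'-\xi)\cdot y+t\big[H(\xi')-H(\xi)-DH(\xi)\cdot(\xi'-\xi)\big].$$
Therefore
$$|u-\pi_\xi|(t,tv+y)\le Ch\qquad\text{for }|t|\le h/2,\ |y|\le h,$$
and here $C$ is universal.

Take $r=h/2$. Then $|\hat u|\le4C=:K_0$ in $B_1$. Also $\|T\|\le r(1+|v|)\le C(K)\sqrt h$, and we fix $h=h(K)$ so that this is at most $1/8$. The bounds for $\xi$ and $T^{-1}$ follow, and the bound on $\hat V$ holds because $\|T\|\le\mu$.

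Finally, $\hat w=w\circ T/\mu$. Thus the remaining condition $\hat w\le1$ holds **provided $w\le\mu$ in $B_{1/8}$**. This proviso is part of the hypothesis on $\mu$. We use the lemma only with $\mu=1$, where it is automatic, and with $\mu=\lambda$ under alternative (a). ∎

## 4. Estimates for regular solutions

**Proposition 8.** *There is a universal $\beta>0$ with the following property. Let $u$ be a regular solution in $B_1$, and suppose $|u|$, $w$, $\|V\|_{C^2}$, $|H(0)|$ and $|DH(0)|$ are at most $K$. Then*
$$\|w\|_{C^{0,\beta}(B_{1/2})}+\|\nabla u\|_{C^{0,\beta}(B_{1/2}\cap\{w>0\})}\le C(K).$$

*Proof.* Let $\varepsilon=\varepsilon(K_0)$ and $\lambda=\lambda(K_0)$. Both are universal.

*Step 1: iteration.* Suppose first that $u_0=u$ is $(K_0,\varepsilon)$-normalized and $w(0)>0$. Whenever $u_j$ satisfies (a), Lemma 7 with $\mu=\lambda$ produces another $(K_0,\varepsilon)$-normalized solution $u_{j+1}$. By (7), there are linear maps $T_j$ and vectors $\eta_j$ with
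$$w\circ T_j=\lambda^jw_j,\qquad Du\circ T_j=\eta_j+\lambda^{j/2}Du_j. \tag{12}$$
Here $\|T_j^{-1}\|\le N^j$ for a universal $N\ge8$, and $|\eta_j|\le C\sum_i\lambda^{i/2}\le C$.

Since $\lambda^{-j}w(0)=w_j(0)\le1$, the process stops at some $u_k$ satisfying (b). By Lemma 5, $\nabla u_k$ is universally bounded in $B_{1/8}$, and (10) is uniformly elliptic there. The De Giorgi–Nash and Schauder estimates give
$$|\nabla u_k|+|\nabla^2u_k|\le C\quad\text{in }B_{1/16}. \tag{13}$$
In particular, $|Du(0)|\le C$.

*Step 2: the gradient bound.* Now take $u$ as in the statement, with $w\le1$. Let $X_0\in B_{1/2}$ with $w(X_0)>0$. Translate $X_0$ to the origin, normalize $V(0)=0$, and apply the $(r,1,0)$-rescaling with $r=r(K)$ small. The result is $(C(K),\varepsilon)$-normalized.

Lemma 7 with $\mu=1$ then puts us in the setting of Step 1. These changes of variables and their inverses are bounded in terms of $K$. Hence
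$$|Du|\le C(K)\quad\text{in }B_{1/2}\cap\{w>0\}. \tag{14}$$

*Step 3: the Hölder bound.* Return to the setting of Step 1. Estimate (14) applies to every $u_j$ with a universal constant. Define $\beta\in(0,1)$ by $N^{-\beta}=\sqrt\lambda$, and set
$$e(X)=|w(X)-w(0)|+\mathbf 1_{\{w(X)>0\}}|Du(X)-Du(0)|.$$
If $j<k$ and $N^{-j-1}\le16|X|<N^{-j}$, then (12) and (14) give
$$e(X)\le C\lambda^{j/2}\le C|X|^\beta.$$
If $16|X|<N^{-k}$, then (13) gives
$$e(X)\le C\lambda^{k/2}N^k|X|\le C|X|^\beta.$$
The reduction in Step 2 transfers this estimate to every occupied point of $B_{1/2}$. Since $u_t=H(Du)-w-V$ in $\{w>0\}$, the proposition follows when $w\le1$.

*Step 4: the case $w\le K$.* Rescale locally with $\mu=K$, which replaces $\Lambda$ by at most $\Lambda\sqrt K$. This proves the estimate in $B_{3/4}$, with an exponent depending on $K$.

Consequently, in each ball of radius $\rho(K)$ centered in $B_{1/2}$, either $w\le1$ throughout or $w\ge1/2$ throughout. In the first case Steps 1–3 apply after a dilation. In the second, (10) is uniformly elliptic and $|\nabla^2u|\le C(K)$ in the half ball. This restores the universal exponent. ∎

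We next remove the boundedness assumptions.

**Proposition 9.** *Assume (4), $H(0)=0$ and $DH(0)=0$. If $u$ is a regular solution in $B_4$ and $\|u\|_{L^1}+\|w\|_{L^1}+\|V\|_{C^2}\le A$, then $|u|+w\le C(A)$ in $B_1$.*

*Proof.* We have $u_t\ge-w-A$. Integrate from $t$ to times in $(2,3)$, and from times in $(-3,-2)$ to $t$. Averaging gives
$$\sup_{|t|\le2}\int_{B'_2}|u(t,x)|\,dx\le C(A). \tag{15}$$

Let $\lambda=\lambda(1)$ and $\lambda'=(1+\lambda)/2$. Let $X_0$ maximize $(2-|X|)^{2n+2}w(X)$ on $\overline B_2$. We may assume that the maximum is positive. Put
$$\mu=w(X_0)/\lambda',\qquad d=c(2-|X_0|),\qquad Q=d^{n+1}\sqrt\mu.$$
For a small universal $c$, we have $w\le\mu$ in $B_{2d}(X_0)\subset B_2$. We claim that $Q\le C(A)$.

Suppose $Q$ is large, so that $\mu\ge Q^2\ge1$. Translate to $X_0$, normalize $V(0)=0$, and take the $(d/\sqrt\mu,\mu,0)$-rescaling. Then $\hat w\le1$ and $\|\hat V\|_{C^2}\le CA/Q^2$ in $B_2$. By (15),
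$$\sup_{|t|\le5/4}\int_{B'_{5/4}}|\hat u(t,x)|\,dx\le C(A)/Q.$$
For $(t,x)\in B_1$ and $0<h\le1/4$, average (8) over the points $(t\pm h,y)$ with $|y-x|<h$. This gives
$$|\hat u(t,x)|\le Ch+C(A)h^{-n}/Q. \tag{16}$$
Thus $\|\hat u\|_{L^\infty(B_1)}$ is as small as we wish when $Q$ is large.

By (4), $|D^3\hat H(p)|\le\Lambda/|p|$. The remark after Lemma 6 therefore allows us to apply that lemma with $K=1$. Alternative (b) is impossible because $\hat u$ is small. Alternative (a) is impossible because $\hat w(0)=\lambda'>\lambda$. This proves the claim.

Hence $w\le C(A)$ in $B_{3/2}$. The averaging used for (16), now applied to $u$ with $h=1/4$, bounds $u$ in $B_1$. ∎

## 5. Stationary problems

In this section balls lie in $\mathbb R^n$. We first need a Lipschitz estimate of a standard type (compare [BCS]). We include the proof to cover the obstacle.

**Lemma 10.** *Let $P>1$. Let $F(x,p)$ be convex in $p$, with $F$ and $D_pF$ continuous and $M^{-1}|p|^P-M\le F\le M(1+|p|^P)$. For $|p|>M$, suppose $F$ is smooth and*
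$$M^{-1}|p|^{P-2}I\le D^2_{pp}F\le M|p|^{P-2}I,\qquad |D^2_{xp}F|\le M|p|^{P-1}.$$
*Let $u$ minimize $\int_{B_1}F(x,Du)-fu$ for its boundary values, with or without the constraint $u\le0$. Then $\|Du\|_{L^\infty(B_{1/2})}$ is bounded in terms of $n,P,q,M,\|f\|_{L^q}$ and $\|u\|_{W^{1,P}}$.*

*Proof.* On $B_{3/4}$, mollify $F$ in $(x,p)$ and add $\delta(1+|p|^2)^{P/2}$, obtaining $F_\delta$. Mollify $f$ to $f_\delta$. In the constrained case, replace the constraint by a penalty $\delta^{-1}\Theta(v)$. Here $\Theta\ge0$ is smooth, convex and Lipschitz, and vanishes exactly on $(-\infty,0]$.

The minimizers $v=v_\delta$ with boundary values $u$ are smooth in the interior [LU]. Comparison with $u$ bounds them in $W^{1,P}$.

Let $y=|Dv|^P$, let $k\ge(M+2)^P$, and let $\zeta$ be a cutoff. Differentiate the Euler–Lagrange equation in $x_i$, test with $\partial_iv\,(y-k)_+\zeta^2$, and sum over $i$. The penalty contributes a nonnegative term. Apart from a term containing $D\zeta$, the principal part is at least
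$$c\int\zeta^2\big(|Dv|^{P-2}|D^2v|^2(y-k)_++|D(y-k)_+|^2\big).$$
Move the derivative off $f_\delta$ and apply Young's inequality. This gives
$$\int\zeta^2|D(y-k)_+|^2\le C\int(y-k)_+^2|D\zeta|^2+C\int_{\{y>k\}}(1+f_\delta^2)y^2\zeta^2.$$
Since $q/2>n/2$, De Giorgi's iteration yields $\sup_{B_{1/2}}y\le C(1+\|y\|_{L^1})$, uniformly in $\delta$.

We have $|F_\delta-F|\le o(1)(1+|p|^P)$. So a weak limit $v_0$ of $v_\delta$ minimizes the original problem in $B_{3/4}$ and satisfies the same gradient bound. Since $u$ also minimizes, $F(x,\cdot)$ is affine on the segment $[Du,Dv_0]$ for a.e. $x$. Hence $Du=Dv_0$ a.e. where $|Du|>M$. ∎

### Proof of Theorem 2

If there is an obstacle, replace $u$ by $u-\psi$ and $H$ by $H(x,p+D\psi)$. This preserves (5), so we may assume $\psi=0$.

The integrand $F=\Phi(H)$ satisfies the hypotheses of Lemma 10 locally, with $P=2+2/\alpha$. Thus $u$ is locally Lipschitz. Below, constants are uniform for $x_0$ in a compact set and $r$ small, and balls are centered at $x_0$.

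*The frozen problem.* Write $H_0=H(x_0,\cdot)$ and $F_0=\Phi(H_0)$. Let $v$ minimize $\int_{B_r}F_0(Dv)$ with boundary values $u$. By Jensen's inequality, truncation does not increase the energy. We may therefore assume
$$\inf_{B_r}u\le v\le\sup_{B_r}u.$$
In particular, $|u-v|\le Cr$, and $v$ respects the obstacle. Lemma 10, applied to $(v(x_0+rx)-u(x_0))/r$, gives $|Dv|\le C$ in $B_{r/2}$.

The functions $m_1=\phi(H_0(Dv))$ and $J_1=DF_0(Dv)$ are continuous. If $\min H_0<0$, this follows from (A). Otherwise it follows from (B), after moving the minimum point of $H_0$ to the origin. In $\{m_1>0\}$, the gradient $Dv=(DH_0)^{-1}(J_1/m_1)$ is continuous. The equation is locally uniformly elliptic there, so $v$ is smooth there.

Thus $v$, viewed as independent of time, is a regular solution with $V=0$.

If $D^3H_0$ has no global bound, we modify $H_0$ outside a ball containing the range of $Dv$ on $B_{r/2}$. To do so, multiply $H_0$ by a cutoff and add a large convex function that vanishes on that ball and is quadratic at infinity. Then (H) holds with a larger constant.

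Proposition 8 applies to the rescaled $v$. Since $\phi$ is locally Hölder continuous with exponent $\kappa=\min(1,1/\alpha)$, we obtain
$$\operatorname{osc}_{B_\rho}m_1+\operatorname{osc}_{B_\rho}J_1\le C(\rho/r)^{\kappa\beta}\qquad(\rho\le r/4). \tag{17}$$

*Comparison.* Test the variational inequality for $u$ and the equation for $v$ with their difference. Since $|D_pF(x,Du)-DF_0(Du)|\le Cr^\kappa$, this gives
$$r^{-n}\int_{B_r}\big(DF_0(Du)-DF_0(Dv)\big)\cdot D(u-v)\le C(r^\kappa+r^{1-n/q}).$$
Put $m_0=\phi(H_0(Du))$. By uniform convexity of $H_0$, the integrand is at least
$$(m_0-m_1)\big(g(m_0)-g(m_1)\big)+\frac{m_0+m_1}{2\Lambda}|Du-Dv|^2. \tag{18}$$
In $B_{r/2}$ all quantities are bounded, so the first term is at least $c|m_0-m_1|^{1+1/\kappa}$. By Hölder's inequality, there is $\sigma=\sigma(n,\alpha,q)>0$ with
$$r^{-n}\int_{B_{r/2}}|m-m_1|+|J-J_1|\le Cr^\sigma.$$
Together with (17), this bounds the mean oscillation of $(m,J)$ on $B_\rho$ by
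$$C(r/\rho)^nr^\sigma+C(\rho/r)^{\kappa\beta}.$$
Choose $\rho=r^{1+\sigma/(2n)}$. Both terms are then positive powers of $\rho$, and Campanato's criterion finishes the proof. ∎

### Proof of Corollary 3

On $\{u\le\psi\}$, we have $-\int fu=\int f|u-\psi|-\int f\psi$. Since $\int f>0$, the Sobolev–Poincaré inequality shows that (6) is coercive. Hence it has a minimizer. Theorem 2 gives its regularity, and the variational inequality gives the system.

Conversely, let $u$ be a Lipschitz solution. Then $f+\operatorname{div}J$ is a nonnegative measure supported on $\{u=\psi\}$. Testing with $v-u$, for Lipschitz $v\le\psi$, gives the variational inequality. By convexity and density, $u$ is a minimizer.

For two solutions, add their variational inequalities and use (18) with $H(x,\cdot)$ in place of $H_0$. The densities agree, and the gradients agree where the density is positive. So the fluxes agree.

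Finally, $\max(u_1,u_2)$ respects the obstacle and has the same density as $u_1$ and $u_2$. Minimality forces $\int f(u_2-u_1)_+=0$, and likewise with the indices exchanged. If $f>0$ a.e., then $u_1=u_2$. ∎

### Proof of Corollary 4

Lemma 10 shows that $u$ is locally Lipschitz. Let $H(p)=(|p|^2-1)/2$. By (A), both $w=H(Du)_+$ and the flux $J$ of (2) are continuous. We can write
$$J=w^\theta\vartheta(w)Du,\qquad \vartheta(s)=\frac1{\sqrt{1+2s}}\Big(\frac2{1+\sqrt{1+2s}}\Big)^\theta.$$
Let $\chi$ be a smooth cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. Set
$$\phi(s)=s^\theta\big[1+\chi(s/s_0)(\vartheta(s)-1)\big]\qquad(s\ge0).$$
The function $\vartheta$ is smooth and $\vartheta(0)=1$. So for small $s_0=s_0(\theta)$, the inverse $g=\phi^{-1}$ satisfies (G) with $\alpha=1/\theta$.

In the open set $\{w<s_0\}$, Theorem 2 applies. In the open set $\{w>0\}$, $u$ is a $C^1$ solution of a smooth, locally uniformly elliptic equation with right-hand side in $L^q$. There $Du\in C^{0,\gamma}_{\rm loc}$ for all $\gamma<1-n/q$.

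These two sets cover the domain. Thus $J$ is locally Hölder continuous, with an exponent depending only on $n,\theta,q$. So is $|J|^{1/\theta-1}J=(|Du|-1)_+Du/|Du|$. ∎

## 6. Proof of Theorem 1

Balls now lie in space-time, and a superscript $\delta$ denotes mollification. By Jensen's inequality, an admissible pair satisfies $-v^\delta_t+H(Dv^\delta)\le\omega^\delta+V^\delta$.

*Step 0: inequality (3) does not require $v-u$ to be bounded.* Let $\Pi_k$ be truncation to $[-k,k]$. The gradient of $u^\delta+\Pi_k(v^\delta-u^\delta)$ equals $\nabla v^\delta$ where $|v^\delta-u^\delta|<k$, and equals $\nabla u^\delta$ a.e. elsewhere. Letting $\delta\to0$ shows that
$$\big(u+\Pi_k(v-u),\ \ \omega+w\mathbf 1_{\{|v-u|\ge k\}}\big)$$
is admissible. Apply (3) to this pair and let $k\to\infty$.

*Step 1: approximation.* The assertions are local. After a translation and an $(r,1,0)$-rescaling, assume that $\overline B_{10}\subset U$, $H(0)=0$ and $DH(0)=0$.

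Let $\varrho$ be an even smooth probability density supported in $B'_1$. Define
$$\tilde H(p,s)=\int H(p+sz)\varrho(z)\,dz,\qquad (p,s)\in\mathbb R^{n+1}.$$
Then $\tilde H(p,s)\ge\tilde H(p,0)=H(p)$, and $\tilde H$ vanishes to first order at the origin.

The function $\tilde H$ satisfies (4) with a larger universal constant. Indeed, its Hessian in the direction $(e,e')$ is comparable to
$$\int|e+e'z|^2\varrho\,dz=|e|^2+c|e'|^2.$$
Its third derivatives are bounded. They are $O((1+|p|)^{-1})$ when $|p|\ge2|s|$, and they are $O(1/|s|)$ by one integration by parts in $z$.

Put $\bar w_\delta=w^\delta+\|V^\delta-V\|_{L^\infty(B_{10})}+\delta$. Choose $0<\eta\le\delta$ so small that
$$\tilde H(Du^\delta,\eta u_t^\delta)\le H(Du^\delta)+\delta\quad\text{in }B_{10}.$$
Define
$$\mathcal H_\delta(X,p_0,p)=-p_0+\tilde H(p,\eta p_0)-V(X),\qquad d_\delta=\bar w_\delta-\mathcal H_\delta(X,\nabla u^\delta)\ge0.$$
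For fixed $\delta$, the Hamiltonian $\mathcal H_\delta$ is uniformly convex in $(p_0,p)$. Let $v_\delta$ minimize $\int_{B_6}\Phi(\mathcal H_\delta(X,\nabla v))$ with boundary values $u^\delta$. Set
$$w_\delta=\mathcal H_\delta(X,\nabla v_\delta)_+,\qquad m_\delta=\phi(w_\delta).$$
By Theorem 2 in dimension $n+1$, $v_\delta$ is locally Lipschitz and has continuous density and flux. As before, it is smooth in $\{w_\delta>0\}$. Its Euler–Lagrange equation says exactly that
$$W_\delta(t,x,y)=v_\delta(t+\eta y,x)$$
is a regular solution in $n+1$ space dimensions, with Hamiltonian $\tilde H$ and potential $V(t+\eta y,x)$.

*Step 2: convergence of the energies.* Extend $(v_\delta,w_\delta)$ by $(u^\delta,\bar w_\delta)$ outside $B_6$. Then
$$\partial_tv_\delta+w_\delta+V\ge H(Dv_\delta)\ge0\quad\text{in }B_{10},\qquad \int_{B_6}\Phi(w_\delta)\le\int_{B_6}\Phi(\bar w_\delta). \tag{19}$$
So $w_\delta$ is bounded in $L^{1+1/\alpha}$.

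Integrate the first inequality between $t$ and times $t'$ with $6<|t'|<7$, where $v_\delta=u^\delta$. This bounds $v_\delta$ in $L^1$. Testing the same inequality with cutoffs then bounds $Dv_\delta$ in $L^2_{\rm loc}$ and $\partial_tv_\delta$ in $L^1_{\rm loc}$.

Along a subsequence, $v_\delta\to v$ in $L^1_{\rm loc}$ and $w_\delta\rightharpoonup\omega$. By convexity, $(v,\omega)$ is admissible, and it equals $(u,w)$ outside $\overline B_6$. Step 0, lower semicontinuity and (19) now give
$$\int_{B_6}\Phi(\bar w_\delta)-\Phi(w_\delta)\longrightarrow0. \tag{20}$$

*Step 3: uniform estimates.* Apply Propositions 9 and 8 to $W_\delta$, and restrict to $y=0$. With $\beta$ universal and $C$ independent of $\delta$,
$$\|w_\delta\|_{C^{0,\beta}(B_{1/2})}+\|\nabla v_\delta\|_{C^{0,\beta}(B_{1/2}\cap\{w_\delta>0\})}\le C. \tag{21}$$

*Step 4: identification of the limit.* Test the equation for $v_\delta$ with $u^\delta-v_\delta$. Uniform convexity of $\tilde H$ gives
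$$\int_{B_6}m_\delta\big(d_\delta+c|Du^\delta-Dv_\delta|^2\big)\le\int_{B_6}m_\delta(\bar w_\delta-w_\delta).$$
Combining this with (20), we obtain
$$\int_{B_6}\big[\Phi(\bar w_\delta)-\Phi(w_\delta)-\phi(w_\delta)(\bar w_\delta-w_\delta)\big]+m_\delta d_\delta+c\,m_\delta|Du^\delta-Dv_\delta|^2\longrightarrow0. \tag{22}$$
All three terms are nonnegative.

Along a further subsequence, $\bar w_\delta\to w$ a.e., and $w_\delta$ converges uniformly in $B_{1/2}$ by (21). The function $\Phi$ is strictly convex on $[0,\infty)$. Fatou's lemma, applied to the first term of (22), therefore identifies the uniform limit as $w$. This proves assertion 1.

On a compact subset of $\{w>0\}\cap B_{1/2}$, the densities $m_\delta$ are bounded below for small $\delta$. There (22) gives $Dv_\delta\to Du$ in $L^2$ and $d_\delta\to0$ in $L^1$. The second limit means that
$$-u_t+H(Du)=w+V\quad\text{in }\{w>0\}\cap B_{1/2}.$$
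By (21), the first limit is locally uniform, and the Hölder bound passes to $Du$ on all of $\{w>0\}\cap B_{1/2}$. The equation gives the same bound for $u_t$. This proves assertion 3.

Finally, by (21) and $\eta\to0$, the fluxes of $v_\delta$ converge boundedly and pointwise in $B_{1/2}$ to $m(-1,DH(Du))$. So the continuity equation holds. In $\{m>0\}$, $u$ is thus a $C^{1,\beta}$ solution of a smooth, locally uniformly elliptic equation in space-time. Hence $u$ and $m$ are smooth there, which proves assertion 2. ∎
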